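# On the Bernoulli property for accessible partially hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burns and Wilkinson proved that a $C^2$, volume-preserving, center bunched partially hyperbolic diffeomorphism has the Kolmogorov property as soon as it is accessible. We show that accessibility does not lead any further, to the Bernoulli property. For every $r<3$ we construct a volume-preserving $C^r$ partially hyperbolic diffeomorphism that is accessible and Kolmogorov but not Bernoulli. The $C^2$ examples can be made to miss center bunching by an arbitrarily small margin.

## Introduction

The argument that Hopf invented to prove ergodicity usually proves more. For geodesic flows in negative curvature, the stable and unstable foliations yield first the Kolmogorov property and then an isomorphism with a Bernoulli shift [OW]. Pesin [Pe] obtained the same conclusion for every mixing, volume-preserving $C^2$ diffeomorphism with nonzero Lyapunov exponents. This paper asks how much of that chain survives under partial hyperbolicity.

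A diffeomorphism $f$ of a closed manifold $M$ is *partially hyperbolic* if it preserves a splitting $TM=E^s\oplus E^c\oplus E^u$ and, for some metric, unit vectors $v^s,v^c,v^u$ in the three bundles satisfy
$$\|Tfv^s\|<\nu<\gamma<\|Tfv^c\|<\hat\gamma^{-1}<\hat\nu^{-1}<\|Tfv^u\|,$$
with $\nu,\hat\nu<1$. In our examples these four rates are constants. The bundles $E^s$ and $E^u$ are tangent to foliations $\mathcal W^s$ and $\mathcal W^u$.

**Definition.** The map $f$ is *accessible* if any two points are joined by a path made of finitely many arcs, each inside a leaf of $\mathcal W^s$ or $\mathcal W^u$. It is *center bunched* if $\nu,\hat\nu<\gamma\hat\gamma$.

Pugh and Shub proposed accessibility as the mechanism that makes Hopf's argument work in this setting. Burns and Wilkinson [BW] showed that it gives the Kolmogorov property for center bunched, volume-preserving $C^2$ maps. Generic results without bunching have recently been announced; see the account in [RH].

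The step from Kolmogorov to Bernoulli is much less understood. It is known for mixing isometric extensions of Bernoulli shifts [Ru1], for exponentially mixing diffeomorphisms [DKRH], and for several special families [PTV, DK, Do]. In the other direction, Katok [Kat] found smooth Kolmogorov maps that are not Bernoulli, and further examples appear in [Ru2, KRHV, DDKN].

These counterexamples are skew products whose cocycle takes values in a flow, or another abelian action, with orbits of positive codimension in the fiber. Stable and unstable paths cannot leave those orbits. The maps are therefore at best essentially accessible, and one could hope that true accessibility rules out their behavior. It does not.

**Theorem 0.1.** *Let $2\le r<3$ and $0<\theta<1/(r-1)$. There is a volume-preserving, partially hyperbolic $C^r$ diffeomorphism $f$ of a closed $12$-manifold such that:*

1. *$f$ is accessible;*
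2. *$f$ has the Kolmogorov property;*
3. *$f$ is not isomorphic to a Bernoulli shift.*

*Its rates satisfy $\nu,\hat\nu<(\gamma\hat\gamma)^\theta$.*

Center bunching is the last inequality with $\theta=1$, and for $r=2$ every $\theta<1$ is allowed. By [DKRH], a $C^{1+\alpha}$ diffeomorphism that mixes a smooth measure exponentially is Bernoulli. So we also have:

**Corollary 0.2.** *For every $r<3$ there is an accessible, volume-preserving, partially hyperbolic $C^r$ diffeomorphism that is mixing but not exponentially mixing.*

The construction separates what *all* $su$-paths can do from what *typical* ones do. We start from a version of Kalikow's $T,T^{-1}$ transformation [Kal] whose scenery is a point of $\mathbb T^4$, and we add translations of the scenery. The translation vector is a devil's staircase. Its values fill a curve, which makes the system accessible. Almost surely, however, its value is a rational point of small denominator, and such translations are too few to destroy Kalikow's obstruction.

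A devil's staircase is not differentiable, so the main point is to make this cocycle cohomologous to a $C^r$ one. We do so by pushing its fine scales into the future and the past, along orbits that stretch the steps and shrink their heights.

Moving the terms of a series along orbits is the device of Sinai and Bowen [Bo]. The induction on scales in Section 5 follows the scheme of [Kal], which was adapted to algebraic sceneries in [Ru2, DDKN]. What is added to it here is tolerance of the translations.

We do not settle the Pugh–Shub conjecture that essential accessibility implies ergodicity. Our examples are neither center bunched nor $C^\infty$, and we leave the following open.

**Question.** Is an accessible, volume-preserving partially hyperbolic diffeomorphism Bernoulli if it is $C^2$ and center bunched? What if it is $C^\infty$?

Section 2 describes the example and derives Theorem 0.1 from three propositions. These are proved in Sections 3, 4 and 5.

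## 1. Preliminaries

### 1.1. Notational conventions

We write $m$ for normalized volume, $|E|$ for the Haar measure of $E\subset\mathbb T^4$, and $E^\eta$ for the $\eta$-neighborhood of $E$. The construction depends on a large integer $L$. The letter $K$ denotes constants independent of $L$. The letter $C$ denotes constants that may depend on $L$, but not on points, times or scales.

Put
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad A'=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The first two matrices are symmetric and positive definite, with larger eigenvalues $\omega=(3+\sqrt5)/2$ and $\omega'=3+2\sqrt2$. We have $JAJ^{-1}=A^{-1}$. Let $e_u,e_s$ be orthonormal expanding and contracting eigenvectors of $A$.

### 1.2. Skew products and holonomy

Let $g$ be a symmetric automorphism of a torus $X$ whose eigenvalues are $\lambda^{\pm1}$. Let $f(x,\cdot)=(gx,f_x(\cdot))$ be a $C^2$ skew product on $X\times F$, where $F$ is a closed manifold and each $f_x$ preserves volume. Suppose that $\|Tf_x^{\pm1}\|\le\Lambda<\lambda/4$.

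We recall some standard facts [HPS, AV]. The map $f$ is partially hyperbolic with $E^c=TF$, and one may take $\nu=\hat\nu=2/\lambda$ and $\gamma=\hat\gamma=1/(2\Lambda)$. Its strong leaves are the graphs of the holonomies
$$h^s_{x,\bar x}=\lim_{n\to\infty}(f^n_{\bar x})^{-1}\circ f^n_x,\qquad h^u_{x,\bar x}=\lim_{n\to\infty}f^n_{g^{-n}\bar x}\circ(f^n_{g^{-n}x})^{-1},$$
defined for $\bar x$ in the stable, respectively unstable, leaf of $x$. The limits are uniform. They are volume-preserving homeomorphisms of $F$ and depend continuously on $(x,\bar x)$ within local leaves.

Composing holonomies around closed $su$-paths in $X$ based at $0$ gives a group $\mathcal G$ of homeomorphisms of $F$.

**Lemma 1.1.** *If $\mathcal G$ is transitive on $F$, then $f$ is accessible. If $\mathcal G$ is ergodic on $F$, then $f$ has the Kolmogorov property.*

**Proof.** The first claim holds because $g$ is accessible.

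For the second, let $E$ belong to the Pinsker algebra. By [BP, Proposition 5.1], $E$ agrees mod $0$ with a $\mathcal W^s$-saturated set and with a $\mathcal W^u$-saturated set. So there is a conull set of good points $x\in X$ such that holonomies between good points match the sections $E_x\subset F$ mod $0$.

In a product box of $X$, choose an unstable plaque on which almost every point is good, and a good point $x_0$ on it. Let $[x]$ be the stable projection of $x$ to this plaque. For almost every $x$ in the box,
$$E_x=h^s_{[x],x}\,h^u_{x_0,[x]}E_{x_0}\pmod 0.$$
The right side depends continuously on $x$ in $L^1(F)$. Hence $x\mapsto E_x$ has a continuous version, and by continuity this version is invariant under all holonomies. Its value at $0$ is $\mathcal G$-invariant, so $m(E)$ is $0$ or $1$. $\diamond$

### 1.3. Two commuting automorphisms

For $t=(t^1,t^2)\in\mathbb R^2$ let $B^t=A^{t^1}\otimes(A')^{t^2}$, a symmetric matrix acting on $\mathbb R^4$. For $w\in\mathbb Z^2$ it is an automorphism of $\mathbb T^4$. Two of the four eigenvalues of $B^w$ are $e^{\ell_\pm(w)}$, where
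$$\ell_\pm(w)=w^2\log\omega'\pm w^1\log\omega .$$

The common eigenvectors are the four Galois conjugates of $(1,\frac{\sqrt5-1}2)\otimes(1,\sqrt2-1)$. Their inner products with a nonzero $\xi\in\mathbb Z^4$ are the conjugates of a nonzero algebraic integer, so their product has modulus at least $1$. Therefore
$$\text{each eigencomponent of }\xi\text{ has length at least }K^{-1}|\xi|^{-3}.\tag{1}$$

**Lemma 1.2.** *There is a constant $K$ with the following property. Let $0<\eta<1/2$, let $E_1,\dots,E_{12}\subset\mathbb T^4$ be Borel sets, and let $w_1,\dots,w_{12}\in\mathbb Z^2$. Suppose that, for $\ell=\ell_+$ or $\ell=\ell_-$, the numbers $\ell(w_i)$ are pairwise at least $K\log(1/\eta)$ apart. Then*
$$\Big|\bigcap_iB^{-w_i}E_i\Big|\le 2^{12}\prod_i|E_i^\eta|.$$

**Proof.** Take a Fejér kernel $\Phi$ of degree $h=O(1/\eta)$ with half of its mass in the $\eta$-ball. The trigonometric polynomial $\varphi_i=2\,\Phi*1_{E_i^\eta}$ dominates $1_{E_i}$ and has integral $2|E_i^\eta|$.

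Expanding in Fourier series, $\int\prod\varphi_i\circ B^{w_i}=\prod\int\varphi_i$ unless $\sum B^{w_i}\xi_i=0$ for frequencies $\xi_i$ of size $O(h)$, not all zero. In such a relation, choose $i$ with $\xi_i\ne0$ and $\ell(w_i)$ largest, and project to the eigenline belonging to $\ell$. By (1), the $i$th term has length at least a constant times $h^{-3}e^{\ell(w_i)}$. The other terms are $O(h\,\eta^Ke^{\ell(w_i)})$. For large $K$ they cannot cancel it. $\diamond$

### 1.4. Concentration in Bernoulli shifts

The next lemma is a form of the blowing-up property of Marton and Shields [MS].

**Lemma 1.3.** *Suppose that $(M,m,f)$ is isomorphic to a Bernoulli shift. Let $\pi:M\to\mathbb T^4$ be measurable and let $\rho>0$. There are $\kappa>0$ and sets $M_n$ with $m(M_n)\to1$ such that the following holds for large $n$.*

*If $Z\subset M_n$ and $m(Z)\ge e^{-\kappa n}$, then there is a set $Z^*$ of measure at least $1/3$ such that each $q\in Z^*$ has a partner $q'\in Z$ with*
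$$d(\pi f^jq,\pi f^jq')<\rho\quad\text{for all but } n/8\text{ of the times }0\le j<n.$$

**Proof.** Choose a finite-valued map $\pi'$, depending on $b$ consecutive coordinates of the shift, such that $d(\pi,\pi')<\rho/2$ outside a set of measure less than $1/24$. Let $M_n$ consist of the points that visit this set at most $n/24$ times before time $n$. Put
$$\varphi(q)=\min_{q'\in Z}\#\{0\le j<n:\pi'f^jq\ne\pi'f^jq'\}.$$
This function depends on at most $n+b$ independent coordinates, changes by at most $b$ when one of them is altered, and vanishes on $Z$. McDiarmid's inequality [Mc] gives
$$e^{-\kappa n}\le m(Z)\le\exp\Big(-\frac{2(\int\varphi)^2}{(n+b)b^2}\Big).$$
For small $\kappa$ we get $\int\varphi\le n/48$. Take $Z^*=M_n\cap\{\varphi\le n/24\}$. $\diamond$

## 2. The main theorem

Fix $a$ with $(r-1)/2<a<\min\{1,1/(2\theta)\}$. For a large integer $L$, put $L'=\lceil L/a\rceil$ and
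$$\mu=\omega^L,\qquad\lambda=\omega^{L'},\qquad\text{so that}\quad\mu^{1/a}\le\lambda\le\omega\mu^{1/a}.$$
The base is $X=\mathbb T^2\times\mathbb T^2$, with points $x=(x',x'')$ and map $g=A^{L'}\times A^{L'}$.

### 2.1. The control system

We first build a smooth system on $Y=X\times P\times\mathbb T^2$, where $P=\mathbb T^2$. Its points are $y=(x,p,t)$. The data listed below do not depend on $L$.

*Squares.* A square in $P$ is closed and has sides parallel to $e_u$ and $e_s$; we write $cQ$ for the concentric dilate of $Q$. Near $0\in P$ we use coordinates $p=\zeta e_u+\zeta'e_s$.

Let $\delta>0$ be small, and let $W$ be the square of half-side $2\delta$ about $0$. Choose squares $Q^+,Q^-$ of half-side $\delta$ and put $\hat Q^\pm=J^{-1}Q^\pm$. We require the four squares $4Q^\pm,4\hat Q^\pm$ and the disc of radius $4\delta$ about $0$ to be pairwise disjoint.

Let $R$ be a smooth area-preserving diffeomorphism, supported in that disc and equal to $J$ near $W$. Let $\tau:P\to[-1,1]$ be smooth with mean zero, equal to $\pm1$ on $2Q^\pm$, to $\mp1$ on $2\hat Q^\pm$, and to $0$ near $W$.

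*Vector fields.* Choose smooth divergence-free fields $V_0,\dots,V_l$ on $P\times\mathbb T^2$ as follows.

- $V_0=\chi_0(t)V(p)$. Here $V$ is a field on $P$, supported in $\frac12W$ and equal to $e_u$ on the segment $I_0e_u$, where $I_0=[-\delta/4,\delta/4]$. The function $\chi_0$ is supported in $[-\frac14,\frac14]^2$, and $\chi_0(0)=1$.
- $V_1$ is a field on $P$, equal to $e_s$ on $3Q^\pm$ and to $J^{-1}e_s$ on $3\hat Q^\pm$.
- $V_2,\dots,V_{l-2}$ are fields on $P$. They vanish on $2Q^\pm$ and $2\hat Q^\pm$, and they span $TP$ outside the interiors of $3Q^\pm$ and $3\hat Q^\pm$.
- $V_{l-1}=\partial/\partial t^1$ and $V_l=\partial/\partial t^2$.

*Switches.* Choose nonzero points $q_0,\dots,q_l\in\mathbb T^2$, homoclinic to $0$ for $A$ and on distinct orbits. Surround them by disjoint closed discs $O_j\not\ni0$ such that $O_j$ meets the union of these orbits only in $q_j$. Let $b_j:\mathbb T^2\to[0,1]$ be smooth and supported in the interior of $O_j$, with $b_j(q_j)=1$. With $\varepsilon=\delta/10$, put
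$$\beta_j(x)=\varepsilon\,b_j(x')\sin(2\pi x''_1).$$

Now define volume-preserving diffeomorphisms
$$T(p,t)=\big(RA^Lp,\ t+(L\tau(p),0)\big),$$
$$\Gamma(x,\cdot)=\Big(x,\ \exp\sum_{j\ge1}\beta_j(x)V_j\Big),\qquad G(x,\cdot)=\big(x,\ \exp\beta_0(x)V_0\big),$$
$$f_1=(g\times T)\circ\Gamma,\qquad f_0=f_1\circ G.$$
The same formulas define lifts to $\tilde Y=X\times P\times\mathbb R^2$, which we denote by the same letters.

### 2.2. The example

Let $\Sigma$ be the quotient of $\mathbb R^2\times\mathbb T^4$ by $(t+w,z)\sim(t,B^wz)$, $w\in\mathbb Z^2$. Put $F=P\times\Sigma$ and $M=X\times F$. Thus $M$ is a $\mathbb T^4$-bundle over $Y$, of dimension $12$. We write its points as $(y,z)$ with $y\in\tilde Y$. A map or vector field on $\tilde Y$ that commutes with the translations $t\mapsto t+w$ acts on $M$ by leaving $z$ unchanged.

A *section* is a map $u:\tilde Y\to\mathbb R^4$ with $u(x,p,t+w)=B^{-w}u(x,p,t)$. A continuous section defines a volume-preserving homeomorphism $(y,z)\mapsto(y,z+u(y))$ of $M$.

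The heart of the construction is a rough section with a regular coboundary.

**Proposition 2.1.** *For large $L$ there exist a continuous section $U$, a continuous map $\psi:\mathbb R\to\mathbb R^4$ and an integer $D\ge2$ with the following properties.*

1. *The section $\phi=U\circ f_1-U$ is $C^r$.*
2. *$U(y)=\psi(\zeta)$ whenever $x'\in\operatorname{supp}b_0$, $p\in\frac12W$ and $t\in[-\frac14,\frac14]^2$.*
3. *If the orbit of $x'$ misses $O_0$, then $U(y)=0$. If $x'=q_0$, then $U(f_1^ny)\to0$ as $n\to\pm\infty$, uniformly on compact sets of such $y$.*
4. *$\psi(I_0)$ contains $0$ and a nonzero integer vector. For every $k$, the values of $\psi$ lie in $D^{-k}\mathbb Z^4$ outside a set of length at most $2^{-k}$.*

Our example is the volume-preserving $C^r$ diffeomorphism
$$f(y,z)=\big(f_0y,\ z+\phi(Gy)\big).$$

It is a skew product over $g$. Give $F$ the metric $dp^2+dt^2+c^2|B^tdz|^2$. The derivative of $f_x$ is block triangular. Its $(p,t)$-block and its $z$-block have norm at most $KL\mu$, and so do their inverses. The remaining block is $O(c)$. For small $c$, Section 1.2 therefore applies with $\Lambda=KL\mu$. Since $a<1$ and $2a\theta<1$, for large $L$ the map $f$ is partially hyperbolic and $\nu,\hat\nu<(\gamma\hat\gamma)^\theta$.

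The homeomorphism $H(y,z)=(y,z+U(y))$ conjugates $f$ to
$$\tilde f=H^{-1}fH:\ (y,z)\mapsto(f_0y,\ z+\sigma(y)),\qquad\sigma=U-U\circ G.$$
The section $\sigma$ vanishes off the support of $G$. On that support, in the chart $t\in[-\frac14,\frac14]^2$, it equals $\psi(\zeta(y))-\psi(\zeta(Gy))$. Each lattice $D^{-k}\mathbb Z^4$ is invariant under every $B^w$, so
$$m\{y\in Y:\sigma(y)\notin D^{-k}\mathbb Z^4\}\le 2^{1-k}.\tag{2}$$

Although $\sigma$ is almost surely rational, it is enough to make the holonomy group transitive.

**Proposition 2.2.** *The holonomy group $\mathcal G$ of $f$ is transitive and ergodic on $F$.*

Using the fundamental domain $t\in[-\frac12,\frac12)^2$, identify $(M,m)$ with the product measure space $Y\times\mathbb T^4$. Let $w_j(y)\in\mathbb Z^2$ be the translate of the fundamental domain that contains the lift $f_0^jy$. Then $|w_j|\le Cj$, and the $\mathbb T^4$-coordinate of $\tilde f^j(y,z)$ is
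$$z_j(y,z)=B^{w_j(y)}\Big(z+\sum_{i<j}\sigma(f_0^iy)\Big).\tag{3}$$

The last proposition says that few sceneries $z$ can imitate a given sequence, even when $y$ may be chosen to help.

**Proposition 2.3.** *There exist $\rho>0$, integers $n_k\to\infty$ and sets $\Omega_k\subset Y$ with $m(\Omega_k)\ge7/8$ such that the following holds. For a sequence $\alpha=(\alpha_j)_{0\le j<n_k}$ in $\mathbb T^4$, let $\mathcal E_k(\alpha)$ be the set of $z$ for which some $y\in\Omega_k$ satisfies*
$$d(z_j(y,z),\alpha_j)<\rho\quad\text{for all but } n_k/8\text{ of the times }0\le j<n_k.$$
*Then $\sup_\alpha|\mathcal E_k(\alpha)|\to0$ as $k\to\infty$.*

**Proof of Theorem 0.1.** Proposition 2.2 and Lemma 1.1 show that $f$ is accessible and Kolmogorov. In particular $f_0$ is ergodic. The increment of $t$ under $f_0$ has mean zero, because $\tau$ and the $\beta_j$ do. Hence $\max_{j<n}|w_j|=o(n)$ almost everywhere.

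Suppose that $f$, and so $\tilde f$, is Bernoulli. Apply Lemma 1.3 to $\tilde f$, with $\pi(y,z)=z$ and tolerance $\rho/2$, to obtain $\kappa$ and $M_n$. Take $n=n_k$ with $k$ large, and put
$$\Omega=\{y\in\Omega_k:\|B^{w_j(y)}\|\le e^{\kappa n/10}\text{ for all }j<n\}.$$
The set $M_n\cap(\Omega\times\mathbb T^4)$ has measure at least $2/3$.

Divide $\mathbb T^4$ into equal cubes $\Delta$ of side $1/\lceil e^{\kappa n/5}\rceil$, and let $Z_\Delta=M_n\cap(\Omega\times\Delta)$. At least half of the cubes satisfy $m(Z_\Delta)\ge|\Delta|/3\ge e^{-\kappa n}$. For each of these, Lemma 1.3 gives a set $Z_\Delta^*$ of measure at least $1/3$. By averaging, some point $q\in M$ belongs to $Z^*_\Delta$ for at least one sixth of all the cubes.

Let $\alpha_j=\pi\tilde f^jq$. If $q\in Z_\Delta^*$, then $q$ has a partner $(y,z')\in\Omega\times\Delta$. By (3), replacing $z'$ by any $z\in\Delta$ moves each $z_j$ by at most $2e^{-\kappa n/10}<\rho/2$. So $\Delta\subset\mathcal E_k(\alpha)$. Thus $|\mathcal E_k(\alpha)|\ge1/6$, which contradicts Proposition 2.3. $\diamond$

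## 3. The transfer function

This section proves Proposition 2.1.

### 3.1. A tree of intervals

The linear flow in the direction $e_u$ is minimal. Hence there is an integer $N$, with $\mu/K\le N\le\mu/4$, such that every $e_u$-segment of length $\mu\delta/2$ contains $2N$ disjoint closed subsegments of length $\delta/2$, of which $N$ lie in $\frac12Q^+$ and $N$ lie in $\frac12Q^-$.

Call $I_0$ the interval of depth $0$. Given an interval $I$ of depth $k$, of length $\mu^{-k}\delta/2$, apply the preceding remark to $A^{(k+1)L}(Ie_u)$ and pull back. This gives $2N$ *children* of $I$, of depth $k+1$, with $N$ of each sign.

An interval of depth $k$ thus carries signs $s_1,\dots,s_k$, and $A^{nL}(Ie_u)\subset\frac12Q^{s_n}$ for $1\le n\le k$. Put $S_n=s_1+\dots+s_n$. The intervals of depth $k$ have total length at most $2^{-k}$.

The rotation $R$ acts as a mirror: over these intervals, the past of an orbit repeats its future.

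**Lemma 3.1.** *Let $y=(x,p,t)\in\tilde Y$ with $x'\in O_0$ and $p\in W$. Suppose that $\zeta$ lies in an interval of depth $k$ with signs $s_1,\dots,s_k$. Write $f_1^ny=(x_n,p_n,t_n)$ and $\beta=(\beta_{l-1},\beta_l)$. Then for $1\le n\le k$ we have $p_n\in Q^{s_n}$, $p_{-n}\in\hat Q^{s_n}$, and*
$$p_n=A^{nL}p+\sum_{i=1}^{n-1}\mu^{i-n}\beta_1(x_i)e_s,\qquad t_n=t+(LS_{n-1},0)+\sum_{i=1}^{n-1}\beta(x_i),$$
$$Jp_{-n}=A^{nL}p-\sum_{i=1}^{n}\mu^{i-n}\beta_1(x_{-i})e_s,\qquad t_{-n}=t+(LS_n,0)-\sum_{i=1}^{n}\beta(x_{-i}).$$

**Proof.** We argue by induction on $n$. The stated expressions for $p_n$ and $Jp_{-n}$ differ from $A^{nL}(\zeta e_u)\in\frac12Q^{s_n}$ by at most $2\delta/\mu+2\varepsilon<\delta/2$. So the points lie in the interiors of the stated squares.

On those squares $R$ is the identity and $\tau$ is constant. The map $\Gamma$ translates $t$ by $\beta$, and it translates $p$ by $\beta_1e_s$ on $Q^\pm$ and by $\beta_1J^{-1}e_s$ on $\hat Q^\pm$. At time $0$ the map $\Gamma$ is the identity, since $x'\in O_0$.

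For negative times, the first step uses $A^{-L}R^{-1}p=A^{-L}J^{-1}p=J^{-1}A^Lp$. The later steps use $A^{-L}J^{-1}=J^{-1}A^L$. $\diamond$

### 3.2. A rational staircase

Write $\mathbb R^4=E^+\oplus E^-$, where $B^{(L,0)}$ multiplies $E^\pm$ by $\mu^{\mp1}$, and let $v=v^++v^-$ be the corresponding decomposition of a vector. No nonzero rational vector lies in $E^+$ or in $E^-$. This is why we need children of both signs.

Fix an integer $D\ge\mu^3$. For an interval $I$ of depth $k$, let $k^+$ and $k^-$ count its positive and negative signs.

**Lemma 3.2.** *One can assign a vector $v_I\in D^{-k}\mathbb Z^4$ to each interval $I$ of depth $k$ so that $v_I$ is the sum of the vectors of the children of $I$, and*
$$|v_I^\pm|\le C_0(2/N)^k\mu^{-2k^\mp}.\tag{4}$$
*Moreover $v_{I_0}=0$, and the leftmost child of $I_0$ receives a nonzero integer vector.*

**Proof.** Give the first two children of $I_0$ the vectors $e$ and $-e$, where $e\in\mathbb Z^4\setminus\{0\}$, and give the others $0$. Choose $C_0\ge4$ so that (4) holds at depth $1$.

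Let $I$ have depth $k\ge1$. Provisionally give $v_I^+/N$ to each positive child and $v_I^-/N$ to each negative child. These vectors sum to $v_I$, and they satisfy (4) with a factor $2$ to spare.

Order the children from left to right, and round the partial sums to nearest points of $D^{-k-1}\mathbb Z^4$. The total is unchanged. Each vector changes by at most $2D^{-k-1}\le\frac12C_0\mu^{-3(k+1)}$. This is at most half of the right side of (4) at depth $k+1$. $\diamond$

If $n^\pm\le k^\pm$ count the signs among $s_1,\dots,s_n$, then $\mp S_n=-n+2n^\mp$. So (4) gives
$$|B^{(LS_n,0)}v_I|\le C(2/N)^k\mu^{-n}\qquad(0\le n\le k).\tag{5}$$

Let $\vartheta$ be a smooth function equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Put
$$\psi_k(\zeta)=\sum_{I\text{ of depth }k}v_I\,\vartheta\Big(\frac{\zeta-\min I}{\operatorname{length}I}\Big),\qquad\Delta_k=\psi_{k+1}-\psi_k.$$
Then $\psi_0=0$, and $\Delta_k$ is supported in the intervals of depth $k$. On such an interval, (5) gives
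$$|B^{(LS_n,0)}\Delta_k^{(j)}|\le C(2/N)^k\mu^{-n}\mu^{jk}\qquad(0\le n\le k,\ 0\le j\le3).\tag{6}$$
In particular $\psi=\sum_k\Delta_k$ is continuous. Outside the intervals of depth $k$ it equals $\psi_k$ and takes values in $D^{-k}\mathbb Z^4$. It also takes the values $0$ and $e$ on $I_0$. This proves part 4 of the proposition.

### 3.3. Spreading the staircase along orbits

Choose a smooth function $\chi(x',\zeta',t)$ with compact support in $\operatorname{int}O_0\times(-2\delta,2\delta)\times(-\frac13,\frac13)^2$, equal to $1$ on $\operatorname{supp}b_0\times[-\delta,\delta]\times[-\frac14,\frac14]^2$.

Let $u_k$ be the section that, over the fundamental domain, equals $\chi\,\Delta_k(\zeta)$ for $p\in W$ and vanishes for $p\notin W$. We measure sections by the norms
$$\|u\|_j=\max_{i\le j}\ \sup_{\tilde Y}|B^t\partial^iu|,$$
which are equivalent to $C^j$ norms on the compact manifold $Y$.

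**Lemma 3.3.** *For $|n|\le k$ and $0\le j\le3$,*
$$\|u_k\circ f_1^{-n}\|_j\le C(4/N)^k\mu^{-|n|}\big(\lambda^{|n|}+\mu^{k-|n|}\big)^j.$$

**Proof.** The formulas of Lemma 3.1 hold near each point $y$ of the support of $u_k$. Solve them locally for $y$ in terms of $f_1^ny$.

The coordinate $\zeta$ is then an affine function of slope $\mu^{-|n|}$. The derivatives of order $j\ge1$ of $x$, $\zeta'$ and $t$ are at most $C\lambda^{j|n|}$. For $\zeta'$ this follows from $\sum_{i\le|n|}\mu^i\lambda^{j(|n|-i)}\le C\lambda^{j|n|}$.

So each derivative falling on $\chi$ costs a factor $\lambda^{|n|}$, and by (6) each derivative falling on $\Delta_k$ costs a factor $\mu^{k-|n|}$. Finally, since $\varepsilon$ is small, Lemma 3.1 shows that $B^{t_n}$ is the product of $B^{(LS_{|n|},0)}$ and a matrix of norm at most $C2^{|n|}$. The estimate now follows from (6). $\diamond$

The two costs balance at time $\bar k=\lfloor ak/(1+a)\rfloor$. Define
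$$U=\sum_{k\ge0}\ \sum_{|n|\le\bar k}u_k\circ f_1^{-n}.$$
Lemma 3.3 with $j=0$ shows that this series converges uniformly.

**Proof of Proposition 2.1.** The inner sums telescope:
$$\phi=U\circ f_1-U=\sum_{k\ge0}\big(u_k\circ f_1^{\bar k+1}-u_k\circ f_1^{-\bar k}\big).$$
For $k\ge1$ we have $\bar k+1\le k$, so Lemma 3.3 applies to both terms. When $|n|$ is $\bar k$ or $\bar k+1$,
$$\mu^{-|n|}\le C\mu^{-ak/(1+a)},\qquad\lambda^{|n|}+\mu^{k-|n|}\le C\omega^k\mu^{k/(1+a)}.$$
We also have $N\ge\mu/K$. Interpolating between $j=2$ and $j=3$, we find that the $k$th term has $C^r$ norm at most
$$C\Big(K\mu^{(r-1-2a)/(1+a)}\Big)^k.$$
Since $r<1+2a$ and $K$ is independent of $L$, the series converges in $C^r$ when $L$ is large. This proves part 1.

By Lemma 3.1, the terms of $U$ with $n\ne0$ are supported over $Q^\pm\cup\hat Q^\pm$. Over $W$, therefore, $U=\sum u_k=\chi\psi$ in the fundamental domain. This proves part 2.

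The first claim of part 3 holds because $u_k$ vanishes unless $x'\in O_0$. For the second, the orbit of $q_0$ meets $O_0$ only once. So for $x'=q_0$,
$$U(f_1^ny)=\sum_{k:\ \bar k\ge|n|}u_k(y),$$
which is a tail of a uniformly convergent series. Part 4 was proved in Section 3.2. $\diamond$

## 4. The holonomy group

This section proves Proposition 2.2. We compute the holonomy around some homoclinic loops.

Over $\{0\}\times\mathbb T^2$ all the $\beta_j$ vanish, and so does $U$. Every fiber map there equals $T$. Hence the holonomies along $su$-paths inside $\{0\}\times\mathbb T^2$ are the identity, and a loop based at any point $x^*=(0,x'')$ contributes its holonomy to $\mathcal G$.

The point $x=(q_j,x'')$ lies in both the stable and the unstable leaf of $x^*$. The resulting loop has holonomy
$$h=h^s_{x,x^*}\circ h^u_{x^*,x}=\lim_{n\to\infty}T^{-n}\circ f^{2n}_{g^{-n}x}\circ T^{-n}.$$
Put $s=\beta_j(x)=\varepsilon\sin(2\pi x_1'')$, which can be any number in $[-\varepsilon,\varepsilon]$.

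Suppose first that $j\ge1$. Then $U$ vanishes over the orbit of $x$. All the fiber maps along this orbit equal $T$, except $f_x=T\circ\exp(sV_j)$. So $h=\exp(sV_j)$, and $\mathcal G$ contains the flows of $V_1,\dots,V_l$. These flows leave $z$ unchanged.

Now let $j=0$. Along the orbit of $x$, the fiber maps of $\tilde f$ equal $T$, except $\tilde f_x=T\circ\Psi^s$. Here $\Psi^s$ is the flow that covers $\exp(sV_0)$ and, on the support of $V_0$, adds to $z$ the initial value of $\psi(\zeta)$ minus its final value. Thus
$$h=\lim_{n\to\infty}\big(T^{-n}H_{g^nx}T^n\big)\circ\Psi^s\circ\big(T^nH_{g^{-n}x}^{-1}T^{-n}\big).$$
The outer factors translate $z$ by $U\circ f_1^n$ and by $-U\circ f_1^{-n}$. They tend uniformly to the identity, by part 3 of Proposition 2.1. So $\mathcal G$ contains the flow $\Psi^s$.

**Ergodicity.** The fields $V_2,\dots,V_{l-2}$ span $TP$ on a connected open set $P_0$ containing the complement of the interiors of $3Q^\pm$ and $3\hat Q^\pm$. Every point of $P$ has a neighborhood that is carried into $P_0$ by the flow of $V_1$.

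Let $\varphi\in L^\infty(F)$ be $\mathcal G$-invariant, and lift it to $P\times\mathbb R^2\times\mathbb T^4$. Over $P_0$ its derivatives in $p$ and $t$ vanish as distributions, so there it is a function of $z$ alone. By invariance under the flow of $V_1$, it is the same function of $z$ everywhere. Since $\varphi$ descends to $F$, this function is invariant under every $B^w$. The automorphism $B^{(1,0)}$ is ergodic, so $\varphi$ is constant.

**Transitivity.** By the same remarks, the flows of $V_1,\dots,V_l$ act transitively on $P\times\mathbb R^2$. It remains to show that the stabilizer of the torus over $(p,t)=(0,0)$ acts transitively on that torus.

Let $\mathcal T\subset\mathbb R^4$ be the group of vectors by which elements of $\mathcal G$ translate this torus. The flows of $V_{l-1}$ and $V_l$ at integer times act on it by the maps $B^w$. So $\mathcal T$ is invariant under these maps.

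Given $\zeta_1,\zeta_2\in I_0$, use the flows of $V_1,\dots,V_{l-2}$ to move $p$ from $0$ to $\zeta_1e_u$. Then apply $\Psi^{\zeta_2-\zeta_1}$, and return from $\zeta_2e_u$ to $0$ by the first flows. This shows that $\psi(\zeta_1)-\psi(\zeta_2)\in\mathcal T$.

Hence $\mathcal T$ contains the group generated by the curves $B^w\psi(I_0)$. These curves pass through $0$, so that group is path connected. A path connected subgroup of $\mathbb R^4$ is a linear subspace [Ya]. This subspace is invariant under all $B^w$, so it is a sum of common eigenlines. It also contains a nonzero integer vector. By (1), it is all of $\mathbb R^4$. $\diamond$

## 5. Matching sceneries

This section proves Proposition 2.3. We first control the walk $w_j$ and the translations $\sigma$, and then argue by induction on scales.

### 5.1. Bad blocks

The increment of $t^2$ under $f_0$ is $\beta_l(x)$, a smooth function of mean zero on the base. It is not a continuous coboundary. Indeed, a transfer function would be constant on $\{0\}\times\mathbb T^2$, while the sum of $\beta_l$ along the orbit of $(q_l,x'')$ is $\varepsilon\sin(2\pi x_1'')$.

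For a Hölder function of mean zero that is not a coboundary over a hyperbolic toral automorphism, the distribution function of the normalized $n$th Birkhoff sum is within $C/\sqrt n$ of a nondegenerate Gaussian one. This is the Berry–Esseen theorem of [GH, CP], applied through a Markov partition. Consequently
$$m\{y:|w^2_{j+n}(y)-w^2_j(y)|\le b\}\le Cb/\sqrt n\qquad(b\ge1).\tag{7}$$

Let $n_1$ be a large integer, and put $n_{k+1}=n_k^6$ and $d_k=\lceil2\log_2n_k\rceil$. Define $\mathcal B_k\subset Y$ to be the set of $y$ for which at least one of the following holds.

(a) $\sigma(f_0^jy)\notin D^{-d_k}\mathbb Z^4$ for some $0\le j<n_k$.

(b) We have $k\ge2$ and, with $n=n_{k-1}$, some interval of length $4n^2$ contains $w^2_{in}(y)$ for more than $n^{5-1/4}$ of the indices $0\le i<n^5$.

**Lemma 5.1.** *If $n_1$ is large, then $\sum_km(\mathcal B_k)\le1/64$.*

**Proof.** By (2), alternative (a) has probability at most $2/n_k$.

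For (b), count the pairs $(i,i')$ with $|w^2_{in}-w^2_{i'n}|\le4n^2$. By (7), their expected number is at most
$$n^5+Cn^5\sum_{d=1}^{n^5}\frac{n^2}{\sqrt{dn}}\le Cn^9.$$
Under (b) there are more than $n^{10-1/2}$ such pairs. So (b) has probability at most $Cn^{-1/2}$. $\diamond$

The rationality of $\sigma$ is used only through the following consequence of (3). If $y\notin\mathcal B_k$ and $0\le j<n_k$, then
$$z_j(y,z)=B^wz+\sigma_0,\qquad w=w_j(y),\quad|w|\le Cn_k,\quad\sigma_0\in D^{-d_k}\mathbb Z^4/\mathbb Z^4.\tag{8}$$
The number of possible triples $(j,w,\sigma_0)$ is at most $n_k^c$, for an exponent $c\ge1$ that is independent of $k$ and $n_1$.

### 5.2. The induction

We charge an orbit segment both for its mismatches and for its bad blocks. Put
$$\operatorname{bad}_k(y)=\sum_{i=1}^k\frac{n_i}{n_k}\,\#\{0\le j<n_k/n_i:f_0^{jn_i}y\in\mathcal B_i\},$$
$$\operatorname{cost}_k(y,z,\alpha,\rho')=\operatorname{bad}_k(y)+\frac1{n_k}\#\{0\le j<n_k:d(z_j(y,z),\alpha_j)\ge\rho'\}.$$
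The cost of a segment of length $n_{k+1}$ is the average cost of its $n_k^5$ consecutive blocks of length $n_k$, plus $1$ if $y\in\mathcal B_{k+1}$.

Set
$$p_0=12c+1,\qquad\rho=n_1^{-p_0-c},\qquad\rho_k=(1+2^{-k})\rho,\qquad\varepsilon_k=\tfrac14+2^{-k-1}.$$
Let $E_k(\alpha)$ be the set of $z$ such that $\operatorname{cost}_k(y,z,\alpha,\rho_k)\le\varepsilon_k$ for some $y\in Y$. Define $E_k'(\alpha)$ in the same way, with $\rho_{k+1}$ in place of $\rho_k$. These sets are open.

For $j<n_k$, the map $z\mapsto z_j(y,z)$ has Lipschitz constant at most $e^{Cn_k}$. Hence
$$E_k'(\alpha)^{\eta_k}\subset E_k(\alpha),\qquad\text{where }\eta_k=2^{-k-1}\rho\,e^{-Cn_k}.\tag{9}$$

**Lemma 5.2.** *If $n_1$ is large, then $|E_k(\alpha)|\le n_k^{-p_0}$ for all $k$ and all $\alpha$.*

**Proof.** A segment of cost at most $\varepsilon_1=1/2$ has $y\notin\mathcal B_1$ and at least one match. By (8), $E_1(\alpha)$ is covered by $n_1^c$ affine preimages of balls of radius $2\rho$. So $|E_1(\alpha)|\le n_1^c(4\rho)^4\le n_1^{-p_0}$.

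Assume the bound at scale $k$, and write $n=n_k$. Let $z\in E_{k+1}(\alpha)$, with witness $y$. Since $\varepsilon_{k+1}<1$, we have $y\notin\mathcal B_{k+1}$. Cut $\alpha$ into consecutive blocks $\alpha^{(i)}$ of length $n$, for $0\le i<n^5$.

Let $\mathcal I$ be the set of indices whose block has cost at most $\varepsilon_k$, at tolerance $\rho_{k+1}$. By Markov's inequality,
$$\#\mathcal I\ge(1-\varepsilon_{k+1}/\varepsilon_k)\,n^5\ge2^{-k-1}n^5.$$
For each $i\in\mathcal I$ we have $z_{in}(y,z)\in E_k'(\alpha^{(i)})$.

We claim that, for $\ell=\ell_+$ or $\ell=\ell_-$, there are twelve indices $i\in\mathcal I$ whose values $\ell(w_{in})$ are pairwise at least $n^2$ apart. Otherwise, for each sign, these values are covered by eleven intervals of length $2n^2$. Since $\ell_+(w)+\ell_-(w)=2w^2\log\omega'$, the numbers $w^2_{in}$ with $i\in\mathcal I$ are then covered by $121$ intervals of length $4n^2$. Alternative (b) fails for $y$, so $\#\mathcal I\le121\,n^{5-1/4}$. When $n_1$ is large, this contradicts the lower bound for $\#\mathcal I$, whatever the value of $k$.

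By the claim and (8), $E_{k+1}(\alpha)$ is covered by at most $n_{k+1}^{12c}$ sets of the form
$$\bigcap_{h=1}^{12}B^{-w_{(h)}}\big(E_k'(\alpha^{(i_h)})-\sigma_{(h)}\big),$$
in which the values of $\ell_+$, or those of $\ell_-$, at the points $w_{(h)}$ are pairwise at least $n^2$ apart. When $n_1$ is large, $n_k^2\ge K\log(1/\eta_k)$ for every $k$. Lemma 1.2, the inclusion (9) and the inductive hypothesis then bound the measure of each such set by $2^{12}n^{-12p_0}=2^{12}n_{k+1}^{-2p_0}$. Therefore
$$|E_{k+1}(\alpha)|\le2^{12}\,n_{k+1}^{12c-2p_0}\le n_{k+1}^{-p_0}.\qquad\diamond$$

**Proof of Proposition 2.3.** Let $\Omega_k=\{y:\operatorname{bad}_k(y)\le1/8\}$. The map $f_0$ preserves volume, so Lemma 5.1 gives $\int\operatorname{bad}_k\le1/64$. Hence $m(\Omega_k)\ge7/8$.

If $z\in\mathcal E_k(\alpha)$, its witness has cost at most $1/4<\varepsilon_k$ at tolerance $\rho_k>\rho$. So $\mathcal E_k(\alpha)\subset E_k(\alpha)$, and Lemma 5.2 finishes the proof. $\diamond$
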